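# Pure hyponormal operators have cyclic adjoints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the adjoint of every pure hyponormal operator on a separable Hilbert space has a dense $G_\delta$ set of cyclic vectors. This settles the hyponormal form of the Deddens–Wogen problem, whose subnormal case was solved by Feldman in 1999. We also determine the multiplicity of the adjoint of every hyponormal operator, extend the theorem to arbitrary families of hyponormal operators, and answer a question of Feldman on common cyclic vectors. The proof combines Runge's theorem with a random selection argument that gives any two vectors disjoint spectral supports after a small perturbation.

## 1. Introduction

Throughout, $H\neq\{0\}$ is a separable complex Hilbert space and operators are bounded. We write $[x]_S$ for the closed span of $x,Sx,S^2x,\dots$. The vector $x$ is *cyclic* for $S$ if $[x]_S=H$. A set is *residual* if it contains a dense $G_\delta$.

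An operator $T$ is *hyponormal* if $T^*T\ge TT^*$. It is *$M$-hyponormal* if
$$\|(T-\mu)^*h\|\le M\|(T-\mu)h\|\qquad(\mu\in\mathbb C,\ h\in H).\tag{1}$$
Hyponormality is the case $M=1$.

An operator is *pure* if it is not normal on any nonzero reducing subspace. Every $T$ splits as $T_p\oplus N$ on $H_p\oplus H_n$, with $T_p$ pure and $N$ normal. Here $H_p$ is the smallest reducing subspace containing the range of $T^*T-TT^*$.

### Previous results

In 1976 Deddens and Wogen [8] asked whether every pure subnormal operator has a cyclic adjoint. The question for the larger class of pure hyponormal operators was taken up by Clancey and Rogers [5] in 1978. The best results I know of are the following.

- Bram [2] proved that a normal operator of spectral multiplicity one is cyclic.
- Wogen [21] proved that pure quasinormal operators have cyclic adjoints. He also found a common cyclic vector for the adjoints of all nonscalar analytic Toeplitz operators. Chan [3] and Bourdon and Shapiro [1] extended this to other spaces of analytic functions.
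- Clancey and Rogers [5] proved that $T^*$ is cyclic if the spaces $\ker(T-\lambda)^*$, for $\lambda\in\sigma(T)\setminus\sigma_{ap}(T)$, span $H$. This covers pure hyponormal operators whose approximate point spectrum has area zero.
- Feldman [11] solved the subnormal problem: a subnormal operator has a cyclic adjoint if and only if its normal part is cyclic or absent. He asked whether the pure operators in the weak* closed algebra $P^\infty(T^*)$ generated by $T^*$ have a common cyclic vector [12].
- Feldman, Miller and Miller [13] characterized, by conditions on local spectra, the hyponormal operators whose adjoints are hypercyclic or supercyclic.

Feldman's solution uses the normal extension, which a hyponormal operator need not have. To my knowledge the hyponormal problem has remained open.

### New results

**Theorem A.** *Let $T$ be hyponormal, or more generally $M$-hyponormal. Then $\{x\in H: H_p\subset[x]_{T^*}\}$ is a dense $G_\delta$ set. In particular, if $T$ is pure, then $T^*$ has a dense $G_\delta$ set of cyclic vectors.*

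Let $m(N)\in\{0,1,\dots,\infty\}$ be the spectral multiplicity of $N$. This is the least number of vectors that generate $H_n$ under $N$ and $N^*$.

**Corollary B.** *If $T=T_p\oplus N$ is $M$-hyponormal, then the least number of vectors whose $T^*$-orbits span a dense subspace is $\max\{1,m(N)\}$. Thus $T^*$ is cyclic if and only if $N$ is cyclic or absent.*

**Theorem C.** *Let $\mathcal T$ be any family of hyponormal operators on $H$, commuting or not. Suppose there is no nonzero common reducing subspace on which all of them are normal. Then the unital algebra generated by $\{T^*:T\in\mathcal T\}$ has a residual set of cyclic vectors. In particular, every pure subnormal tuple has a cyclic adjoint.*

Call a holomorphic function *nondegenerate* if it is nonconstant on every component of its domain.

**Theorem D.** *Let $T$ be pure and hyponormal. Each of the following families has a residual set of common cyclic vectors.*

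1. *All $f(T)^*$, where $f$ is holomorphic and nondegenerate on some neighbourhood of $\sigma(T)$.*
2. *If $\|T\|\le1$: all $f(T)^*$ with $f\in H^\infty(\mathbb D)$ nonconstant.*
3. *If $T$ is subnormal: all pure operators in $P^\infty(T^*)$.*

Part 2 for the unilateral shift is Wogen's theorem. Part 3 answers Feldman's question.

### Method

The starting point is the argument of Dirr and Schönlein [9, Theorem 1] for ensembles of linear systems. They read reachability as cyclicity. When subsystems have disjoint spectra that do not separate the plane, they use Runge polynomials to steer one subsystem while suppressing the others. Related uses of Runge's theorem appear in [5].

A pure hyponormal operator may have connected spectrum, and its adjoint may have no eigenvectors. We therefore split vectors instead of the operator. A vector is cut into pieces carried by small squares, and the squared norms of the pieces have a small sum. Consequently a sparse random selection of pieces, suitably reweighted, almost reproduces the vector. Two vectors can be given disjoint selections, and the Runge argument then applies. This selection step (Lemmas 3 and 4) is the main new ingredient.

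Bounded local resolvents for adjoints of hyponormal operators go back to Putnam [18]. For their use in producing vectors with small local spectrum, see Clancey [4] and Clancey and Wadhwa [6]. Our $\bar\partial$ formulas are in the spirit of Vitushkin's localization and of Putinar [16]. The random selection is a variant of Maurey's empirical method.

## 2. Localized vectors

Let $S$ be an operator on $H$, and let $dA$ denote area measure. A *resolvent function* for $x\in H$ is a function $r\in L^2_{\rm loc}(\mathbb C;H)$ such that
$$(S-\lambda)r(\lambda)=x\quad\text{for almost every }\lambda\in\mathbb C.$$
It need not be unique. The vectors that have a resolvent function form a linear space $\mathcal R(S)$.

For a resolvent function $r$ and $\varphi\in C_c^\infty(\mathbb C)$, put
$$J_r(\varphi)=\int\bar\partial\varphi(\lambda)\,r(\lambda)\,dA(\lambda).$$
For $E\subset\mathbb C$, let $\mathcal L(E)$ be the linear span of all $J_r(\varphi)$, where $r$ is any resolvent function and $\operatorname{supp}\varphi\subset E$. We will often use that $\int\bar\partial\varphi\cdot h\,dA=0$ when $h$ is holomorphic near $\operatorname{supp}\varphi$.

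**Lemma 1.**

(a) *$\mathcal L(E)$ is $S$-invariant. If $K$ is compact and $v\in\mathcal L(K)$, there is a constant $c(v)$ such that $\|p(S)v\|\le c(v)\sup_K|p|$ for all polynomials $p$.*

(b) *$\mathcal R(S)\subset\mathcal L(\mathbb C)$.*

(c) *For open sets $U_i$ we have $\mathcal L(\bigcup U_i)=\sum\mathcal L(U_i)$. Also $\mathcal L(\mathbb C\setminus\sigma(S))=\{0\}$.*

*Proof.* (a) Since $Sr(\lambda)=x+\lambda r(\lambda)$ and $\int\bar\partial\varphi\,dA=0$, we have $SJ_r(\varphi)=J_r(\lambda\varphi)$. Hence
$$p(S)J_r(\varphi)=J_r(p\varphi)=\int p\,\bar\partial\varphi\;r\,dA,$$
which gives both assertions.

(b) Let $r$ be a resolvent function for $x$. Choose $\chi(\lambda)=g(|\lambda|^2)\in C_c^\infty$ equal to $1$ near the disc $|\lambda|\le\|S\|$. Almost everywhere on the support of $\bar\partial\chi=\lambda g'(|\lambda|^2)$ we have $r(\lambda)=-\sum_{n\ge0}\lambda^{-n-1}S^nx$. Integration in polar coordinates gives $J_r(\chi)=\pi x$.

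(c) The first assertion follows from a partition of unity. For the second, $r$ agrees almost everywhere off $\sigma(S)$ with the holomorphic function $(S-\lambda)^{-1}x$. ∎

**Lemma 2.** *Let $T$ be pure and $M$-hyponormal, and let $S=T^*$. There are operators $\Gamma(\lambda)$ of norm at most $M$, with $\lambda\mapsto\Gamma(\lambda)x$ Borel for every $x$, that have the following property. If $r$ is a resolvent function for $x$, then*
$$r_1(\lambda)=\Gamma(\lambda)x+\bar\lambda\,r(\lambda)\tag{2}$$
*is a resolvent function for $Tx$. Moreover, $\mathcal R(S)$ is dense in $H$.*

*Proof.* Put $A_\lambda=S-\lambda$. By (1), $A_\lambda^*A_\lambda\le M^2A_\lambda A_\lambda^*$. Douglas's factorization lemma [10] gives $A_\lambda^*=A_\lambda X_\lambda$ with $\|X_\lambda\|\le M$.

Let $\Gamma(\lambda)$ be $X_\lambda$ followed by the orthogonal projection onto $(\ker A_\lambda)^\perp$. Then
$$(S-\lambda)\Gamma(\lambda)=T-\bar\lambda.\tag{3}$$
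The operator $\Gamma(\lambda)$ is the strong limit of
$$(A_\lambda^*A_\lambda+\tfrac1n)^{-1}A_\lambda^*A_\lambda X_\lambda=(A_\lambda^*A_\lambda+\tfrac1n)^{-1}(A_\lambda^*)^2.$$
The right side is continuous in $\lambda$, which proves measurability. The assertion about (2) follows from (3).

Thus $\mathcal R(S)$ is $T$-invariant. It is also $S$-invariant, because $Sr$ is a resolvent function for $Sx$. Finally, for every $h\in H$,
$$(T^*T-TT^*)h=(A_\lambda A_\lambda^*-A_\lambda^*A_\lambda)h=(S-\lambda)\big(A_\lambda^*-\Gamma(\lambda)A_\lambda\big)h .$$
The function $(A_\lambda^*-\Gamma(\lambda)A_\lambda)h$ is measurable and locally bounded. So the closure of $\mathcal R(S)$ reduces $T$ and contains the range of $T^*T-TT^*$. By purity it equals $H$. ∎

## 3. Separating spectral supports

In this section $S$ is arbitrary. All squares have sides parallel to the axes.

Fix a smooth function $\theta$ supported in $[-1,1]^2$ with $\sum_{k\in\mathbb Z^2}\theta(\,\cdot-k)=1$. For $0<\delta\le1$ and $k\in\mathbb Z^2\subset\mathbb C$, put
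$$\theta_k(\lambda)=\theta(\lambda/\delta-k),\qquad Q_k=\delta\big(k+[-1,1]^2\big).$$
Every point lies in at most nine of the squares $Q_k$, and almost every point lies in exactly four.

**Lemma 3.** *Let $K$ be compact and $v\in\mathcal L(K)$. For each $\delta$ there is a finite decomposition $v=\sum_kv_k$ with $v_k\in\mathcal L(K\cap Q_k)$, such that*
$$\sum_k\|v_k\|^2\to0\qquad\text{as }\delta\to0 .$$

*Proof.* By the triangle inequality in $\ell^2$, it suffices to treat $v=J_r(\varphi)$. Put $v_k=J_r(\varphi\theta_k)$. Only squares meeting $K$ contribute, and these lie in a closed disc $B$ independent of $\delta$.

The function $\bar\partial(\varphi\theta_k)$ is $O(1/\delta)$ and is supported in a set of area $4\delta^2$. Its $L^2$ norm is therefore at most a constant $c$ independent of $k$ and $\delta$. Its integral is zero. So for every $h\in H$, the Cauchy–Schwarz inequality gives
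$$\|v_k\|^2=\Big\|\int\bar\partial(\varphi\theta_k)\,(r-h)\,dA\Big\|^2\le c^2\int_{Q_k}\|r-h\|^2\,dA .$$

Let $g:B\to H$ be continuous, with modulus of continuity $\omega$. Taking $h=g(\delta k)$ and summing over $k$, we get
$$\sum_k\|v_k\|^2\le8c^2\int_B\|r-g\|^2\,dA+8c^2\operatorname{area}(B)\,\omega(\sqrt2\,\delta)^2 .$$
Let $\delta\to0$, and then use the density of the continuous functions in $L^2(B;H)$. ∎

**Lemma 4 (separation).** *Let $K_1,\dots,K_m$ be compact and let $v_j\in\mathcal L(K_j)$. Let $\nu$ be a finite positive Borel measure on $\mathbb C$, and let $\varepsilon>0$. Then there is a finite family of pairwise disjoint closed squares of diameter less than $\varepsilon$, divided into $m$ subfamilies with unions $F_1,\dots,F_m$, such that*
$$\nu(F_1\cup\dots\cup F_m)<\varepsilon\qquad\text{and}\qquad\operatorname{dist}\big(v_j,\mathcal L(K_j\cap F_j)\big)<\varepsilon\quad(1\le j\le m).$$

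*Proof.* Fix $\rho\in(0,1/m)$ with $9m\rho\,\nu(\mathbb C)<\varepsilon/2$. Give the points of $\mathbb Z^2$ independent random labels. Each of the labels $1,\dots,m$ has probability $\rho$, and the label $0$ has probability $1-m\rho$.

Let $\xi_{j,k}$ be the indicator of the event that $k$ has label $j$ and all 24 points $l$ with $0<|l-k|_\infty\le2$ have label $0$. Its mean
$$\kappa=\rho(1-m\rho)^{24}$$
is positive and does not depend on $\delta$.

Let $F_j$ be the union of the squares $Q_k$ that meet $K_j$ and have $\xi_{j,k}=1$. An index is selected for at most one $j$, and distinct selected indices are at $\ell^\infty$ distance at least $3$. Hence all selected squares are pairwise disjoint. Also
$$\mathbb E\,\nu\Big(\bigcup_jF_j\Big)\le m\kappa\sum_k\nu(Q_k)\le9m\rho\,\nu(\mathbb C)<\varepsilon/2 .$$
So $\nu(\bigcup F_j)<\varepsilon$ with probability greater than $1/2$.

Write $v_j=\sum_kv_{j,k}$ as in Lemma 3, and put
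$$v_j'=\kappa^{-1}\sum_k\xi_{j,k}\,v_{j,k}\in\mathcal L(K_j\cap F_j).$$
The variables $\kappa^{-1}\xi_{j,k}-1$ have mean zero and variance at most $1/\kappa$. Those with indices $k$ and $l$ are independent when $|k-l|_\infty>4$. Expanding the Hilbert space norm gives
$$\mathbb E\|v_j'-v_j\|^2\le\frac1\kappa\sum_{|k-l|_\infty\le4}\|v_{j,k}\|\,\|v_{j,l}\|\le\frac{81}{\kappa}\sum_k\|v_{j,k}\|^2 .$$
This tends to $0$ with $\delta$. For small $\delta$, the squares therefore have diameter less than $\varepsilon$, and with probability greater than $1/2$ we have $\|v_j'-v_j\|<\varepsilon$ for all $j$. Some outcome satisfies both requirements. ∎

## 4. Cyclic vectors

**Theorem 5.** *Let $S=S_0\oplus S_1$ on $H=H_0\oplus H_1$. Suppose that $\mathcal R(S_0)$ is dense in $H_0$ and that $S_1$ is normal. Then $\{x:H_0\subset[x]_S\}$ is a dense $G_\delta$ subset of $H$.*

*Proof.* The spaces $\mathcal L(\cdot)$ refer to $S_0$. For $v\in H_0$ and $\varepsilon>0$, the set
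$$O(v,\varepsilon)=\{x\in H:\|p(S)x-v\|<\varepsilon\text{ for some polynomial }p\}$$
is open. The set in the theorem is the intersection of the sets $O(v,1/n)$, where $n\geq 1$ and $v$ runs through a countable dense subset of $H_0$. By Baire's theorem it suffices to show that $O(v,\varepsilon)$ is dense.

Let $u=u_0\oplus u_1\in H$ and $0<\eta<\varepsilon$. Let $\mathsf E$ be the spectral measure of $S_1$, and put $\nu=\|\mathsf E(\cdot)u_1\|^2$. By Lemma 1(b), $\mathcal L(\mathbb C)$ is dense in $H_0$. Approximate $u_0$ and $v$ from this space and apply Lemma 4. We obtain unions of squares $F_1,F_2$ as in that lemma, and vectors $u_0'\in\mathcal L(F_1)$ and $v'\in\mathcal L(F_2)$, with
$$\|u_0'-u_0\|<\eta,\qquad\|v'-v\|<\eta,\qquad\nu(F_1\cup F_2)<\eta^2 .$$

Choose a translate of the dyadic grid all of whose lines are $\nu$-null. Up to a $\nu$-null set, $\mathbb C\setminus(F_1\cup F_2)$ is a countable disjoint union of open squares of this grid. Keep finitely many of them and shrink them slightly. This gives a finite union $F_3$ of disjoint closed squares, disjoint from $F_1\cup F_2$, with $\nu(\mathbb C\setminus F_3)<\eta^2$. Then $u_1'=\mathsf E(F_3)u_1$ satisfies $\|u_1'-u_1\|<\eta$.

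Choose $t>0$ with $t\|v'\|<\eta$, and put
$$x=(u_0'+tv')\oplus u_1' .$$
Then $\|x-u\|<3\eta$.

The set $F_1\cup F_2\cup F_3$ is a finite union of disjoint closed squares, so its complement is connected. By Runge's theorem there are polynomials $p_n$ converging uniformly to $0$ on $F_1\cup F_3$ and to $1/t$ on $F_2$. Lemma 1(a) and the spectral theorem give
$$p_n(S_0)u_0'\to0,\qquad p_n(S_0)(tv')\to v',\qquad p_n(S_1)u_1'\to0 .$$
Thus $p_n(S)x\to v'$, and $x\in O(v,\varepsilon)$. ∎

**Proof of Theorem A.** Apply Lemma 2 to $T_p$. Then apply Theorem 5 with $S_0=T_p^*$ and $S_1=N^*$. ∎

**Proof of Corollary B.** Vectors that generate $H$ under $T^*$ project to vectors that generate $H_n$ under $N^*$. This gives the lower bound. For the upper bound, by Theorem A we may assume that $1\le m=m(N)<\infty$.

The operator $N^*$ is a direct sum of $m$ normal operators of multiplicity one. By Bram's theorem it has a generating tuple $e=(e_1,\dots,e_m)$. The tuples $P(N^*)e$, where $P$ is an $m\times m$ matrix of polynomials, are dense in $H_n^m$.

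Fix such a $P$. The operator $N^*$ has only countably many eigenvalues. So for all but countably many $t\in\mathbb C$, the polynomial $d_t=\det(P+tI)$ is nonzero and vanishes at none of them. Then $d_t(N^*)$ has dense range. By Cramer's rule, the invariant subspace generated by the tuple $(P+tI)(N^*)e$ contains every $d_t(N^*)e_i$. It therefore equals $H_n$.

The generating $m$-tuples for $N^*$ are thus dense, and they form a $G_\delta$ set. By Theorem A and Baire's theorem, there is a tuple $(x_1,\dots,x_m)\in H^m$ whose projections generate $H_n$ and which satisfies $H_p\subset[x_1]_{T^*}$. This tuple generates $H$. ∎

We will use two standard facts about a hyponormal operator $T$ and a closed invariant subspace $Y$, with orthogonal projection $P$. Both follow from the inequalities $\|PT^*y\|\le\|T^*y\|\le\|Ty\|$ for $y\in Y$.

- The restriction $T|_Y$ is hyponormal.
- If $T|_Y$ is normal, then $Y$ reduces $T$.

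In particular, restrictions of pure hyponormal operators are pure.

**Proof of Theorem C.** Let $\mathcal A$ be the algebra in the statement. Call a closed subspace *good* if it is contained in $\overline{\mathcal Ax}$ for a residual set of $x$. By separability, the closed span $Z$ of all good subspaces is the closed span of countably many of them. So $Z$ is good. The closed span of $\mathcal AZ$ is also good, so $Z$ is $\mathcal A$-invariant. Hence $Y=Z^\perp$ is invariant under $\mathcal T$.

Suppose $Y\ne\{0\}$, and let $P$ be the projection onto $Y$. By hypothesis, some $T\in\mathcal T$ has a nonnormal restriction $T|_Y$. The pure part of this restriction acts on a subspace $Y_p\ne\{0\}$. By Theorem A, for a residual set of $x\in H$,
$$Y_p\subset[Px]_{(T|_Y)^*}=\overline{P[x]_{T^*}}\subset\overline{\mathcal Ax+Z}.$$
For a residual set of $x$, the last space equals $\overline{\mathcal Ax}$. So $Y_p$ is good, which contradicts $Y_p\perp Z$. Therefore $Z=H$. ∎

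## 5. Common cyclic vectors

In this section $T$ is pure and hyponormal, and $S=T^*$. We use the following theorem of Putnam [17]; see also [15, Theorem 2.3].

> If an open disc meets the spectrum of a pure hyponormal operator, then the intersection has positive area.

### 5.1. Sets of area zero can be avoided

**Lemma 6.** *If $V\subset U$ are open and $U\setminus V$ has area zero, then $\mathcal L(U)\subset\overline{\mathcal L(V)}$.*

*Proof.* Let $P$ be the projection onto the $T$-invariant subspace $Y=\mathcal L(V)^\perp$. We may assume $Y\ne\{0\}$. Put $\hat S=(T|_Y)^*$, so that $PS=\hat SP$. We first show that $\hat S-a$ is invertible for each $a\in V$.

Choose $\psi(\lambda)=g(|\lambda-a|^2)\in C_c^\infty(V)$, with $g$ smooth and $g(0)=-1/\pi$. Put $\varphi(\lambda)=g'(|\lambda-a|^2)$. Then $\int\varphi\,dA=1$ and $\bar\partial\psi=(\lambda-a)\varphi$. Define a bounded operator $X:H\to Y$ by
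$$Xx=P\int\bar\partial\varphi(\lambda)\,\Gamma(\lambda)x\,dA(\lambda).$$

Let $r$ be a resolvent function for $x$. By (2) and the identity $\bar\lambda\,\bar\partial\varphi=\bar\partial(\bar\lambda\varphi)-\varphi$,
$$Xx=P\Big(J_{r_1}(\varphi)-J_r(\bar\lambda\varphi)+\int\varphi\,r\,dA\Big)=P\int\varphi\,r\,dA .$$
Moreover,
$$(S-a)\int\varphi\,r\,dA=x+J_r(\psi),$$
and $(S-a)r$ is a resolvent function for $(S-a)x$. It follows that
$$(\hat S-a)X=P,\qquad X(S-a)=P\tag{4}$$
on $\mathcal R(S)$. By Lemma 2, these identities hold on $H$.

Next we show that $XJ_r(\chi)=0$ for every $\chi\in C_c^\infty(V)$. If $\chi$ vanishes near $a$, then
$$XJ_r(\chi)=X(S-a)J_r\big(\chi/(\lambda-a)\big)=PJ_r\big(\chi/(\lambda-a)\big)=0 .$$
For general $\chi$, take the usual logarithmic cutoffs $\eta_n\in C_c^\infty$. These equal $1$ near $a$ and satisfy $\|\eta_n\|_2+\|\nabla\eta_n\|_2\to0$. Then $J_r((1-\eta_n)\chi)\to J_r(\chi)$, which proves the assertion.

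Thus $X=XP$, and (4) shows that $X|_Y$ is the inverse of $\hat S-a$.

Consequently $\sigma(\hat S)\cap U$ has area zero. Since $T|_Y$ is pure and hyponormal, Putnam's theorem gives $\sigma(\hat S)\cap U=\emptyset$. So if $r$ is a resolvent function for $x$, then $Pr$ agrees almost everywhere on $U$ with the holomorphic function $(\hat S-\lambda)^{-1}Px$. Hence $P\mathcal L(U)=\{0\}$. ∎

### 5.2. Thin sets

Call a compact plane set *thin* if it is totally disconnected and has area zero. We use two classical facts of dimension theory [14, Chapters II and IV].

- A countable union of totally disconnected compact plane sets is totally disconnected.
- A totally disconnected compact plane set has connected complement.

If $K$ is thin and $f$ is holomorphic near $K$, then $f(K)$ is thin. It has area zero because $f$ is locally Lipschitz. Apart from finitely many critical values, it is a countable union of homeomorphic images of compact subsets of $K$, so it is totally disconnected.

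**Lemma 7.** *Let $C_1,\dots,C_m$ be compact, let $w_j\in\mathcal L(C_j)$, and let $\varepsilon>0$. There are compact sets $C_j\supset C_j^1\supset C_j^2\supset\cdots$ such that the intersections $C_j^\infty=\bigcap_nC_j^n$ are thin and pairwise disjoint, and*
$$\operatorname{dist}\big(w_j,\mathcal L(C_j^n)\big)<\varepsilon\qquad\text{for all }j\text{ and all finite }n .$$

*Proof.* Apply Lemma 4 repeatedly, each time to the sets and approximating vectors produced by the previous step. Use the tolerance $2^{-n}\varepsilon$ at step $n$, and let $\nu$ be area measure on $\bigcup C_j$.

The sets $C_j^1$ are pairwise disjoint. Each $C_j^n$ has area less than $2^{-n}\varepsilon$, and its components have diameter less than $2^{-n}\varepsilon$. The accumulated approximation error is less than $\varepsilon$. ∎

### 5.3. A general theorem

**Theorem 8.** *Let $G$ be a bounded open set such that $\sigma(S)\setminus G$ has area zero. Let $\Phi:H^\infty(G)\to B(H)$ be a bounded unital algebra homomorphism with $\Phi(z)=S$. Then the operators $\Phi(f)$, with $f\in H^\infty(G)$ nondegenerate, have a residual set of common cyclic vectors.*

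*Proof.* **Step 1: localized vectors.** Apply Lemma 6 with $U=\mathbb C$ and $V=G\cup(\mathbb C\setminus\sigma(S))$. Together with Lemmas 1 and 2, this shows that $\mathcal L(G)$ is dense in $H$.

For $f\in H^\infty(G)$ and $\lambda\in G$, put $f_\lambda(z)=(f(z)-f(\lambda))/(z-\lambda)$. The map $\lambda\mapsto f_\lambda$ is holomorphic from $G$ into $H^\infty(G)$. If $r$ is a resolvent function for $x$, then almost everywhere on $G$,
$$\Phi(f)r(\lambda)=f(\lambda)r(\lambda)+\Phi(f_\lambda)x .$$
The last term is holomorphic. Hence $\Phi(f)J_r(\varphi)=J_r(f\varphi)$ for $\varphi\in C_c^\infty(G)$. For compact $K\subset G$ and $v\in\mathcal L(K)$, this gives
$$\|\Phi(f)v\|\le c(v)\sup_K|f|\qquad(f\in H^\infty(G)).\tag{5}$$

**Step 2: reduction to compact families.** For an open disc $\Delta\subset G$ and an integer $k\ge1$, let
$$\mathcal F(\Delta,k)=\big\{f\in H^\infty(G):\ \|f\|_\infty\le k,\ \ |f(z)-f(z')|\ge|z-z'|/k\ \text{ for }z,z'\in\Delta\big\}.$$
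By Montel's theorem, this family is compact under locally uniform convergence.

*Claim. For $w\in\mathcal L(\Delta)$ and $\varepsilon>0$, the set*
$$\Omega=\big\{x:\operatorname{dist}(w,[x]_{\Phi(f)})<4\varepsilon\ \text{ for all }f\in\mathcal F(\Delta,k)\big\}$$
*has dense interior.*

Assume the claim. Intersect these sets over all discs $\Delta\subset G$ with rational centre and radius, all $k$, all $\varepsilon=1/n$, and all $w$ in a countable dense subset of $\mathcal L(\Delta)$. Let $x$ belong to the resulting residual set, and let $f$ be nondegenerate.

The set $V=\{z\in G:f'(z)\ne0\}$ is covered by rational discs $\Delta$ such that $f\in\mathcal F(\Delta,k)$ for some $k$. For each such disc, $\mathcal L(\Delta)\subset[x]_{\Phi(f)}$. By Lemma 1(c), $\mathcal L(V)\subset[x]_{\Phi(f)}$. Since $G\setminus V$ is countable, Lemma 6 and Step 1 give $[x]_{\Phi(f)}=H$.

It remains to prove the claim. Write $\mathcal F=\mathcal F(\Delta,k)$, which we may assume nonempty. Fix $u\in\mathcal L(G)$ and $\eta>0$. We will find an interior point of $\Omega$ within distance $\eta$ of $u$.

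**Step 3: choice of supports.** By Lemma 7 there are compact sets $K^n\subset G$, decreasing to a thin set $K^\infty$, with $\operatorname{dist}(u,\mathcal L(K^n))<\eta$ for all finite $n$.

Let $f\in\mathcal F$. The set $\Delta\cap f^{-1}(f(K^\infty))$ is relatively closed in $\Delta$. It has area zero, since $f|_\Delta$ has a Lipschitz inverse. By Lemma 6 there are a compact set $C_f\subset\Delta$ and a vector $w_f\in\mathcal L(C_f)$ with
$$\|w_f-w\|<\varepsilon,\qquad f(C_f)\cap f(K^\infty)=\emptyset .$$
With $C_f$ fixed, the last condition also holds for all functions near $f$.

By compactness we obtain compact sets $C_1,\dots,C_m\subset\Delta$ and vectors $w_j\in\mathcal L(C_j)$, with $\|w_j-w\|<\varepsilon$, such that each $f\in\mathcal F$ satisfies $f(C_j)\cap f(K^\infty)=\emptyset$ for some $j$. Apply Lemma 7 to these vectors, and put
$$D_j^n=K^n\cup\bigcup_{i\ne j}C_i^n\qquad(1\le n\le\infty).$$

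Take $f\in\mathcal F$ and a corresponding $j$. Since $f$ is injective on $\Delta$, the thin sets $f(C_j^\infty)$ and $f(D_j^\infty)$ are disjoint. Their union has connected complement. Runge's theorem gives a polynomial $q$ such that
$$|q\circ f-1|<\tfrac14\ \text{ on }C_j^n,\qquad|q\circ f|<\tfrac14\ \text{ on }D_j^n\tag{6}$$
for $n=\infty$. Then (6) also holds for some finite $n$. For that $n$ and all larger ones, it holds for all functions in a neighbourhood of $f$.

Using compactness again, we can fix one finite $n$ and a finite set $\mathcal Q$ of polynomials such that every $f\in\mathcal F$ satisfies (6) for some $j$ and some $q\in\mathcal Q$.

**Step 4: construction of the vector.** Choose $u'\in\mathcal L(K^n)$ and $w_j'\in\mathcal L(C_j^n)$ with $\|u'-u\|<\eta$ and $\|w_j'-w_j\|<\varepsilon$. Choose $t>0$ so small that
$$x=u'+t\sum_iw_i'$$
satisfies $\|x-u\|<\eta$. With the constants from (5), choose $\gamma>0$ such that
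$$\gamma\Big(c(u')+t\sum_ic(w_i')\Big)<\varepsilon .$$
By Runge's theorem there is a polynomial $s$ with $|s(\zeta)|<\gamma$ for $|\zeta|\le\frac14$, and $|s(\zeta)-1/t|<\gamma$ for $|\zeta-1|\le\frac14$.

Given $f\in\mathcal F$, take $j$ and $q$ as in (6), and put $p=s\circ q$. Then
$$p(\Phi(f))x-w_j'=\Phi(p\circ f)\Big(u'+t\sum_{i\ne j}w_i'\Big)+t\,\Phi\big(p\circ f-\tfrac1t\big)w_j' .$$
By (5) and (6), this vector has norm less than $\varepsilon$. Hence $\|p(\Phi(f))x-w\|<3\varepsilon$.

Only finitely many polynomials $p$ occur, so the operators $p(\Phi(f))$ are uniformly bounded for $f\in\mathcal F$. A whole neighbourhood of $x$ therefore lies in $\Omega$. ∎

### 5.4. Proof of Theorem D

Write $\tilde f(z)=\overline{f(\bar z)}$.

**Part 1.** Apply Theorem 8 to the Riesz functional calculus of $S$ on each of the sets $G_n=\{z:\operatorname{dist}(z,\sigma(S))<1/n\}$, and intersect the residual sets. If $f$ is as in the statement, then $\tilde f$ is bounded and nondegenerate on $G_n$ for large $n$, and $f(T)^*=\tilde f(S)$.

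**Part 2.** A pure contraction is completely nonunitary. Apply Theorem 8 to the Sz.-Nagy–Foias functional calculus of $S$, with $G=\mathbb D$.

**Part 3.** We use Sarason's theorem [19] in its operator form [7].

> For a pure subnormal operator $T$, there are a bounded open set $G$ with simply connected components $G_1,G_2,\dots$ and an isometric, weak* continuous, unital algebra isomorphism $\Psi:H^\infty(G)\to P^\infty(T)$ with $\Psi(z)=T$. Every $\Psi(f)$ is subnormal.

If $f$ is constant on some $G_j$, then the nonzero range of $\Psi(1_{G_j})$ lies in an eigenspace of $\Psi(f)$. In that case $\Psi(f)$ is not pure. So it suffices to treat the operators $\Psi(f)^*$ with $f$ nondegenerate.

The boundary of $G$ may have positive area, so we change variables. Let $\Delta_j$ be the open disc with centre $2^{-j}$ and radius $2^{-j-2}$, and put $G'=\bigcup_j\Delta_j$. Let $\tau:G\to G'$ map each $G_j$ conformally onto $\Delta_j$. Put $T'=\Psi(\tau)$. This operator is subnormal, and $\sigma(T')\subset\overline{G'}$.

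By Runge's theorem, each $1_{\Delta_j}$ is a uniform limit of polynomials on $G'$. Polynomials are weak* dense in each $H^\infty(\Delta_j)$, and hence in $H^\infty(G')$. Approximating $\tau^{-1}$ by polynomials gives $T\in P^\infty(T')$. A reducing subspace on which $T'$ is normal is therefore also one on which $T$ is normal. So $T'$ is pure.

The set $G'$ is symmetric about the real axis, and its boundary has area zero. Theorem 8 thus applies to $(T')^*$ with $\Phi(g)=\Psi(\tilde g\circ\tau)^*$. Every nondegenerate $f\in H^\infty(G)$ has the form $\tilde g\circ\tau$ with $g\in H^\infty(G')$ nondegenerate. This completes the proof. ∎

## 6. Sharpness of the hypotheses

**The constant in (1) cannot depend arbitrarily on $\mu$.** Operators satisfying (1) with $M=M(\mu)$ are called *dominant* [20]. On $\ell^2(\mathbb Z)$ let $We_n=2^{-|n|}e_{n+1}$, and put $T=W\oplus W^*$. This operator is injective and quasinilpotent, hence pure. Since $\operatorname{ran}W=\operatorname{ran}W^*$, it is dominant by Douglas's lemma. But $T^*$ is not cyclic. By a well-known observation of Deddens on real matrices, $(\bar g,-\bar f)$ is orthogonal to the $T^*$-orbit of $(f,g)$.

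**The exponent 2 in the definition of $\mathcal R(S)$ is optimal for Theorem 5.** For $S=0$ on $\mathbb C^2$, the function $r(\lambda)=-x/\lambda$ solves $(S-\lambda)r(\lambda)=x$ and lies in $L^p_{\rm loc}$ for every $p<2$. This operator is not cyclic.

**Theorem 5 fails on $L^p$ spaces with $1\le p<2$.** Let $S$ be multiplication by $z$ on $L^p(\mathbb D;\mathbb C^2)$. Every bounded function $f$ has the norm-bounded resolvent function $\lambda\mapsto f/(z-\lambda)$. However, the orbit of a nonzero vector $(f_1,f_2)$ lies in the proper closed subspace $\{(g_1,g_2):g_1f_2=g_2f_1\text{ a.e.}\}$.
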